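# The exponents in the theorems of Kannan and Barvinok

Claude

*Autonomous unpublished manuscript*

**Abstract.** Integer programming with $d$ variables and input length $L$ takes time $f(d)L^{O(1)}$. For the other basic problems of short Presburger arithmetic, the known algorithms have an exponent that grows with $d$. We show that this growth is necessary unless FPT = W[1], and we determine its rate under stronger assumptions.

For Kannan's $\forall\exists$ sentences, the Frobenius number and Barvinok–Woods projection counting, we lower the exponent to $2^{O(d)}$. In the other direction, we reduce $k$-Clique to each of these problems with $d=O(\log k)$. In particular, the Frobenius problem is NP-hard with logarithmically many coins. We also prove that counting lattice points in a simplex is #W[1]-hard in the dimension.

Two further results need no assumption. A Kannan-type partition has $L^{2^{\Theta(d)}}$ pieces in the worst case. A Barvinok decomposition of a cone of index $\Delta$ has $(\log\Delta)^{\Theta(d)}$ terms in the worst case.

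## 1. Introduction

Throughout, $L$ is the binary length of the input and $d$ is the number of variables. The letter $f$ denotes a computable function that may change from line to line. Constants in $O(\cdot)$ are absolute, logarithms are binary, and $0\in\mathbb N$.

### 1.1 What was known

A Presburger sentence is *short* if it has a bounded number of variables and inequalities. Nguyen and Pak [NP1] derived a polynomial algorithm for short sentences from a partition theorem of Kannan. They then showed that this partition theorem is false as stated, and that short sentences with three quantifier blocks are NP-hard [NP2].

Below three blocks, the theory rests on Lenstra's algorithm [Le], which solves integer programs in time $f(d)L^{O(1)}$, and on the following four problems.

- **Count.** Count the integer points of a polytope $\{x\in\mathbb R^d:Ax\le b\}$. A special case is the *denumerant*: the number of $x\in\mathbb N^d$ with $a\cdot x=t$, for positive integers $a_i$.
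- **Forall-exists.** Decide whether, for every $y\in\mathbb Z^p$ in a given polyhedron, some $x\in\mathbb Z^n$ satisfies $Ax+By\le c$. Here $d=p+n$.
- **Projection.** Given a polytope in $\mathbb R^{p+n}$, count the $y\in\mathbb Z^p$ that extend to an integer point of it.
- **Frobenius.** Given positive integers $a_1,\dots,a_d$ with gcd $1$ (the *coins*), find the largest integer $F$ that is not a nonnegative integer combination of them.

Each is polynomial for fixed $d$. This is due to Barvinok [Ba] for Count, to Kannan [K1, K2] and Eisenbrand–Shmonin [ES] for Forall-exists, to Barvinok–Woods [BW] for Projection, and to Kannan [K2] for Frobenius.

For Count, the standard recursion gives exponent $O(d\log d)$, although $O(d)$ is often quoted. See [BP], and [XZ] for a recent alternative algorithm. Kannan's method, which underlies the other three algorithms, has exponent $d^{O(d)}$. Bach, Eisenbrand, Rothvoss and Weismantel [BERW] discuss this doubly exponential behaviour and give a pseudopolynomial alternative.

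The known hardness proofs for Frobenius [RA, Ma, Ro] use polynomially many coins. They are compatible with running time $f(d)L^{O(1)}$. To our knowledge, it was open for all four problems whether the exponent must grow at all.

### 1.2 New results

**Theorem 1 (algorithms).** Forall-exists, Projection and Frobenius can be solved in time $f(d)L^{2^{O(d)}}$. Count can be solved in time $f(d)L^{O(d)}$.

An instance of *$k$-SUM*, for $k\ge2$, consists of finite sets $S_1,\dots,S_k\subset\mathbb N$ and a target $T\in\mathbb N$. A solution is a tuple in $S_1\times\dots\times S_k$ with sum $T$.

**Theorem 2 (reductions).**

(a) There is a polynomial-time many-one reduction from $k$-SUM, with $k$ part of the input, to deciding $F\ge\tau$ for $O(\log k)$ coins. The problem also reduces in polynomial time to one instance of Forall-exists, or of Projection, with $p=1$ and with $O(\log k)$ variables and inequalities.

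(b) Counting the solutions of a $k$-SUM instance of length $L$ reduces, in time $2^{O(k)}L^{O(1)}$, to denumerants with $O(k)$ variables and length $L^{O(1)}$.

**Corollary 3.**

1. Unless FPT = W[1], none of the four problems can be solved in time $f(d)L^{O(1)}$. Denumerants are #W[1]-hard under parameterized Turing reductions.
2. Frobenius is NP-hard with $d=O(\log L)$ coins. None of Frobenius, Forall-exists and Projection can be solved in time $L^{2^{o(d)}}$, unless every NP problem can be solved in time $2^{N^{o(1)}}$ on inputs of length $N$.
3. Time $f(d)L^{2^{o(d)}}$ for any of those three problems would give time $f(k)N^{k^{o(1)}}$ for $k$-Clique on $N$ vertices. Time $f(d)L^{o(d)}$ for Count would give time $f(k)L^{o(k)}$ for $k$-SUM.

We do not assume the Exponential Time Hypothesis, whose refutation has recently been claimed (see the discussion in [IP]).

The next two theorems are unconditional. A *piece of rank $\rho$* is a set
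$$\{y\in\mathbb Z^p:\ (y,\kappa)\in\Pi\text{ for some }\kappa\in\mathbb Z^\rho\},$$
where $\Pi$ is a rational polyhedron. The partition theorem refuted in [NP2] used pieces of rank $0$. The valid versions [K2, ES] allow rank $f(d)$. Given a system $Ax+By\le c$, call $y$ *feasible* if some $x\in\mathbb Z^n$ satisfies it.

**Theorem 4 (optimal partitions).**

(a) In time $f(d)L^{2^{O(d)}}$ one can partition $\mathbb Z^p$ into pieces of rank at most $f(d)$, each labelled as entirely feasible or entirely infeasible.

(b) There is $\gamma>0$ such that the following holds for all large $d$. There are systems of arbitrarily large length $L$, with $p=1$, at most $d$ variables and at most $d$ inequalities, such that for every $\rho$ the infeasible set is not a union of fewer than $2^{-\rho}L^{2^{\gamma d}}$ pieces of rank at most $\rho$.

The *index* of a full-dimensional rational simplicial cone is the absolute determinant of its primitive generators. A cone of index $1$ is *unimodular*. A *signed decomposition* of $C$ is an identity of indicator functions $[C]=\sum\pm[C_i]$, valid outside finitely many hyperplanes, with all $C_i$ unimodular.

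**Theorem 5 (signed decompositions).**

(a) Every simplicial cone of index $\Delta$ in $\mathbb R^d$ has a signed decomposition with at most $f(d)(1+\log\Delta)^{d-1}$ terms. It can be computed in time $f(d)L^{O(d)}$.

(b) For each $d\ge2$ there are cones of arbitrarily large index $\Delta$ that need at least $((\log\Delta)/d)^{\lfloor d/2\rfloor}$ terms.

### 1.3 Methods and credit

Kannan's exponent is governed by the size of a Lenstra-type branching tree. No bound $2^{O(n)}$ is known for that size. The best bound for integer programming is $(\log n)^{O(n)}$ [RR]. We allow a large tree and show that it needs only $2^{O(n)}$ distinct directions and rounding operations. The key step is Lemma 8.

For the reductions we store a list of residues in a continued fraction, an idea from [NP2]. We then test $k$ entries against the list with $O(\log k)$ variables. For Count, where no universal quantifier is available, we recover the list from second differences of one Dedekind–Rademacher sum.

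Several ingredients come from elsewhere:

- Lemma 6 is a weak form of Khinchin's transference theorem, proved by Babai's rounding.
- Dyadic boxes are used in [CHKM, K2].
- Repeated pairing by parity appears in [Ha], and the midpoint argument in [LVZ].
- Logarithmic-size encodings like our digit selection are used for bin packing in [JOP].
- The evaluation of Dedekind sums along a continued fraction is classical.
- The functional in Section 7.2 is suggested by the theory of modular symbols.

## 2. Lattice-free polytopes need few directions

Let $A\in\mathbb Z^{m\times n}$ have rows $a_j$, and assume that $Ax\le0$ only for $x=0$. For $b\in\mathbb Z^m$ put
$$K=\{x\in\mathbb R^n:Ax\le b\},\qquad s_j(x)=b_j-a_j\cdot x .$$

A *multiplier* is a vector $\lambda\in\mathbb Q^m$ such that $w_\lambda=\sum_j\lambda_ja_j$ is integral. Define $\varphi_\lambda(x)=\sum_j|\lambda_j|s_j(x)$. This function is affine in $x$, and
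$$|w_\lambda\cdot x-\lambda\cdot b|\le\varphi_\lambda(x)\qquad(x\in K).\tag{1}$$

A *slice* is an affine subspace $H=z+V$ that meets $K$, where $z\in\mathbb Z^n$ and $V$ is a rational linear subspace. The point $z$ need not lie in $K$. Write $\varphi_\lambda(H)$ for the maximum of $\varphi_\lambda$ on $K\cap H$. We say that $\lambda$ *$t$-cuts* $H$ if $w_\lambda$ is not orthogonal to $V$ and $\varphi_\lambda(H)\le t$.

Set
$$\omega_0=n^22^{n^2},\qquad \omega=2(n+1)\omega_0,\qquad W=2^n\omega .$$

**Lemma 6.** Let $Z\subset\mathbb R^n$ be nonempty, compact, convex and symmetric about $0$. If $c+Z$ contains no integer point, then some $w\in\mathbb Z^n$ satisfies $w\cdot c\notin\mathbb Z$ and $\max_{g\in Z}w\cdot g\le\omega_0$.

*Proof.* By compactness we may enlarge $Z$ slightly so that it has interior. By John's theorem there is a Euclidean norm $|\cdot|$ whose unit ball $E$ satisfies $E\subseteq Z\subseteq\sqrt n\,E$.

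Take an LLL-reduced basis $w_1,\dots,w_n$ of $\mathbb Z^n$ for the dual norm $|\cdot|_*$. The product of its lengths is at most $2^{n(n-1)/4}$ times its covolume [LLL]. Let $x_1,\dots,x_n\in\mathbb Z^n$ be the dual basis. The distance from $w_i$ to the span of the other $w_j$ is $1/|x_i|$. Hadamard's inequality therefore gives $|w_i|_*|x_i|\le2^{n(n-1)/4}$.

Round the coefficients in $c=\sum(w_i\cdot c)x_i$ to the nearest integers. The resulting integer point is at distance more than $1$ from $c$. So some $i$ has $w_i\cdot c\notin\mathbb Z$ and $|x_i|>1/n$. Take $w=w_i$. Its maximum on $Z$ is at most $\sqrt n\,|w_i|_*\le\omega_0$. ∎

**Lemma 7.** From $A$ alone one can compute, in time $f(n)L^{O(n)}$, a list $\mathcal L$ of $L^{O(n)}$ multipliers of polynomial length with the following property. For every $b$ such that $K\cap\mathbb Z^n=\emptyset$, every slice is $\omega$-cut by a member of $\mathcal L$.

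*Proof.* Put all unit vectors in $\mathcal L$. Next, let $I$ index $n$ independent rows, with absolute determinant $\Delta_I$. For each choice of
$$\beta_i\in\{0\}\cup\{2^{-t}:t=0,\dots,\lceil\log\Delta_I\rceil\}\qquad(i\in I),$$
consider the multipliers supported on $I$ with $|\lambda_i|\le\beta_i$. Add a maximal linearly independent set of them to $\mathcal L$. To find such a set, repeatedly use Lenstra's algorithm on the $n$ coordinates of $w_\lambda$ to look for a vector outside the current span. There are $L^{O(n)}$ choices of $I$ and $\beta$.

Let $H=z+V$ be a slice, and let $c$ be the centroid of $K\cap H$ in its affine hull. A nonnegative affine function on a convex body of dimension at most $n$ is bounded by $n+1$ times its value at the centroid. So it suffices to find $\lambda\in\mathcal L$ with $w_\lambda\not\perp V$ and $\varphi_\lambda(c)\le2\omega_0$.

The set $Z=\{g:|a_j\cdot g|\le s_j(c)\text{ for all }j\}$ satisfies $c+Z\subseteq K$. Take $w$ from Lemma 6. If $w$ were orthogonal to $V$, then $w\cdot c=w\cdot z$ would be an integer. Hence $w\not\perp V$. By linear programming duality, $w=w_\lambda$ for some $\lambda$ with $\varphi_\lambda(c)\le\omega_0$, supported on a set $I$ of $n$ independent rows.

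If some $i$ has $|\lambda_i|\ge1$ and $a_i\not\perp V$, the $i$th unit vector works. Otherwise subtract from each $\lambda_i$ its integer part, rounded towards zero. This changes $w_\lambda$ by an integer vector orthogonal to $V$, and does not increase $\varphi_\lambda(c)$.

Now $|\lambda_i|<1$, and $\lambda_i\in\Delta_I^{-1}\mathbb Z$ by Cramer's rule. So one of our choices of $\beta$ satisfies $|\lambda_i|\le\beta_i\le2|\lambda_i|$ for all $i$. The multipliers listed for this $\beta$ have $\lambda$ in their span. One of them, $\lambda'$, therefore has $w_{\lambda'}\not\perp V$. It also satisfies $\varphi_{\lambda'}(c)\le2\omega_0$. ∎

The next lemma finds one multiplier that serves a fixed fraction of any family of slices, even when the slices have different directions.

**Lemma 8.** Suppose $K\cap\mathbb Z^n=\emptyset$. For any slices $H_1,\dots,H_N$, with $N\ge1$, some $\lambda\in\mathcal L$ $W$-cuts at least $N/2^{4n+1}$ of them.

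*Proof.* Write $H_i=z_i+V_i$ with $z_i\in\mathbb Z^n$. Since $K$ has no integer point, $\dim V_i\ge1$.

A *block of order $t$* is a set $I$ of $2^t$ indices such that $z_I=2^{-t}\sum_{i\in I}z_i$ is integral. Its *parity* is $z_I\bmod 2$, and its *space* is $V_I=\sum_{i\in I}V_i$. Two disjoint blocks of order $t$ with the same parity form a block of order $t+1$.

Choose a point of $K\cap H_i$ for each $i\in I$. Their average lies in $K$ and in $H_I=z_I+V_I$. So $H_I$ is a slice. Since $\varphi_\lambda$ is affine,
$$\frac1{|I|}\sum_{i\in I}\varphi_\lambda(H_i)\le\varphi_\lambda(H_I)\qquad\text{for every multiplier }\lambda.\tag{2}$$

*Step 1: find many small blocks with the same space.* Suppose we have $N_t\ge N/4^t$ disjoint blocks of order $t$, all with spaces of dimension at least $t+1$. For $t=0$, take the singletons. If at least $N_t/2^{n+1}$ of these blocks have the same space, stop.

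Otherwise, pair blocks with the same parity and different spaces for as long as possible. The unpaired blocks of a given parity all have the same space. So fewer than $2^n\cdot N_t/2^{n+1}=N_t/2$ blocks remain unpaired. We obtain at least $N_t/4$ disjoint blocks of order $t+1$, with spaces of dimension at least $t+2$.

The process stops by $t=n-1$, when every space is $\mathbb R^n$. We then have $N'\ge N/2^{3n-1}$ disjoint blocks of one order $t\le n-1$ with one common space $V$. Call them *basic*.

*Step 2: merge many basic blocks.* Pair the basic blocks by parity, then pair the resulting blocks by parity, and so on. Discard the unpaired blocks in each round.

If $R_s$ blocks are present after $s$ rounds, then $R_{s+1}\ge(R_s-2^n)/2$. Hence $R_s+2^n\ge N'/2^s$. Let $s$ be the last index with $R_s\ge1$. From $R_{s+1}=0$ we get $2^s\ge N'/2^{n+1}$. Thus some block $J$ is a union of $2^s\ge N/2^{4n}$ basic blocks, and $V_J=V$.

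*Step 3: cut the merged slice.* By Lemma 7, some $\lambda\in\mathcal L$ $\omega$-cuts $H_J$. By (2) and Markov's inequality, the mean of $\varphi_\lambda(H_i)$ is at most $2\omega$ in at least half of the basic blocks of $J$.

In such a block, every index satisfies $\varphi_\lambda(H_i)\le2^{t+1}\omega\le W$. The block has space $V$, and $w_\lambda\not\perp V$. So some index $i$ in it has $w_\lambda\not\perp V_i$. Therefore $\lambda$ $W$-cuts at least $2^{s-1}\ge N/2^{4n+1}$ slices. ∎

**The procedure.** Given $b$, start with $\mathcal H_0=\{\mathbb R^n\}$ if $K\ne\emptyset$, and with $\mathcal H_0=\emptyset$ otherwise. The families $\mathcal H_1,\dots,\mathcal H_n$ start empty. For $\ell=0,\dots,n$, repeat the following while $\mathcal H_\ell$ is nonempty.

1. Find the first $\lambda\in\mathcal L$ that $W$-cuts at least a fraction $2^{-4n-1}$ of $\mathcal H_\ell$. If there is none, stop and answer *feasible*.
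2. Compute $\kappa=\lfloor\lambda\cdot b\rfloor$.
3. Remove from $\mathcal H_\ell$ each slice $H$ that $\lambda$ $W$-cuts. Among the subspaces $H\cap\{w_\lambda\cdot x=\kappa+j\}$, for integers $|j|\le W$, put those that are slices into $\mathcal H_{\ell+1}$.

If all families become empty, answer *infeasible*.

**Proposition 9.** The procedure correctly decides whether $K$ has an integer point. It creates at most $f(n)$ subspaces and computes at most $r=2^{O(n)}$ floors.

*Proof.* By (1), every integer point of $K$ always lies in a current slice. So the answer *infeasible* is correct. The answer *feasible* is correct by Lemma 8.

Members of $\mathcal H_\ell$ have dimension $n-\ell$, so no member of $\mathcal H_n$ can be cut. At most $(2W+1)^\ell$ subspaces are created at level $\ell$. Each iteration multiplies $|\mathcal H_\ell|$ by at most $1-2^{-4n-1}$. So a level has at most $1+2^{4n+1}n\ln(2W+1)$ iterations. Finally, $\log W=O(n^2)$. ∎

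## 3. The algorithms

### Proof of Theorem 4(a)

Put $b(y)=c-By$. A solvable integer system $Ax\le b$ has a solution with $\|x\|_\infty\le(n+1)\Delta$, where $\Delta$ bounds the subdeterminants of $[A\ b]$ [Sc, Theorem 17.1]. So we can compute an integer $\mu$ of polynomial length such that the constraint $\|x\|_\infty\le\mu(1+\|y\|_1)$ does not affect feasibility.

Split $\mathbb Z^p$ into $2^p$ parts according to which coordinates are negative. On each part the new constraint is linear. After adding it, we are in the setting of Section 2, with $b$ affine in $y$.

We now run the procedure symbolically. After $i$ floors have been computed, the variables are $\xi=(y,\kappa_1,\dots,\kappa_i)$. There are at most $D=p+r$ of them. Every subspace created so far has the form $H=\{x:Ux=u(\xi)\}$. The rows of $U$ are independent vectors $w_\lambda$, and each coordinate of $u(\xi)$ is a floor variable plus an integer constant.

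Whether $w_\lambda$ is constant on $H$ does not depend on $\xi$. The remaining tests are of two kinds.

*Linear tests* ask whether $H$ meets $K$, and whether $\varphi_\lambda(H)\le W$. Each vertex of $K\cap H$ is determined by $Ux=u(\xi)$ and some tight rows of $A$. This gives at most $m^n$ candidate vertices $v(\xi)$, each affine in $\xi$. The tests are decided by the signs of $s_j(v(\xi))$ and $W-\varphi_\lambda(v(\xi))$.

Over all $H$, $v$, $j$ and $\lambda\in\mathcal L$, these are $R\le f(n)L^{O(n)}$ affine forms of polynomial length. They have at most $(2R+1)^D$ sign patterns on real space. We list the patterns by linear programming, adding one form at a time.

*Congruence tests* ask whether $H$ has an integer point, that is, whether $u(\xi)\in U\mathbb Z^n$. There are at most $f(n)$ such tests. The integer vectors $\xi$ that pass one of them form either the empty set or a coset of a finite-index sublattice.

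Branch over all sign patterns and all outcomes of the congruence tests. Each branch determines either the final answer or the next multiplier $\lambda$. In the second case, introduce a variable $\kappa_{i+1}$ with
$$\kappa_{i+1}\le\lambda\cdot b(y)<\kappa_{i+1}+1,$$
and continue. There are at most $r+1$ rounds of branching. The number of leaves and the running time are therefore at most
$$f(d)L^{O(nDr)}=f(d)L^{2^{O(d)}}.$$

Each $y\in\mathbb Z^p$ reaches exactly one leaf, and its floor variables are uniquely determined. On integer points, strict inequalities can be made weak by clearing denominators. So each leaf has the following description.

> $(\ast)$ The vectors $y$ reaching the leaf correspond bijectively to the integer points $\xi$ of a polyhedron that pass or fail each of at most $f(n)$ congruence tests, as prescribed. The polyhedron has at most $D$ variables and length $f(d)L^{O(n)}$.

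It remains to remove the congruences. Let $G$ be a basis matrix of $U\mathbb Z^n$, so that the test asks whether $G^{-1}u(\xi)$ is integral. Introduce the floors of its coordinates as new variables, and split according to which coordinates equal their floors. Each leaf becomes at most $f(n)$ disjoint pieces of rank at most $f(n)$. ∎

### Proof of Theorem 1

The bound for Count is proved in Section 7.1, independently of this section.

For Forall-exists, apply Lenstra's algorithm to each infeasible piece, intersected with the given polyhedron.

For Frobenius, $F<\tau$ holds exactly when every integer $y\ge\tau$ equals $a\cdot x$ for some $x\in\mathbb N^d$. Use binary search and the classical bound $F<(\max a_i)^2$.

For Projection, restrict $y$ to a box containing the projection of the polytope, and use $(\ast)$ at each feasible leaf. Apply inclusion–exclusion to the congruence tests that must fail. This gives at most $f(n)$ counts of the points of a lattice coset in a polytope. After a change of basis, each is an instance of Count with at most $D$ variables and length $f(d)L^{O(n)}$. It takes time $f(d)L^{O(nD)}$. ∎

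**Boolean formulas.** A Boolean combination of $a$ inequalities is a disjoint union of at most $2^a$ systems. We can run the procedure on these systems one after another, using $2^{a+O(n)}$ floors in all. The same proof then decides short Presburger sentences with two quantifier blocks in time $f(d+a)L^{2^{O(d+a)}}$. The hard instances below have $d+a=O(\log k)$, so the lower bounds also hold for this parameter.

## 4. Hard instances with logarithmically many variables

### 4.1 Three standard reductions

**From Clique to $k$-SUM.** Take a graph on $\{1,\dots,\nu\}$ and a clique size $h\ge2$. Use vectors with one coordinate for each ordered pair $(i,j)$ of distinct elements of $\{1,\dots,h\}$. Unspecified coordinates are zero.

For each $i$, form a set with one vector for every vertex $a$. That vector has $a$ in all coordinates $(i,j)$. For each $i<j$, form a set with one vector for every ordered adjacent pair $(a,b)$. That vector has $\nu-a$ in coordinate $(i,j)$ and $\nu-b$ in coordinate $(j,i)$. The target has $\nu$ in every coordinate.

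Read the vectors as integers in base $2\nu+1$, so that no carries occur. The solutions correspond to ordered $h$-cliques. Here $k=h(h+1)/2$, and the reduction is polynomial in $\nu$ and $h$.

**From $k$ sets to one set.** Add sets $\{0\}$ until $k$ is a power of two. Choose an integer $E>T+k\max\bigcup_j S_j$. Put
$$S=\bigcup_j\{s+E(k+1)^{j-1}:s\in S_j\},$$
and add $E\sum_j(k+1)^{j-1}$ to $T$. A $k$-tuple from $S$ with this sum must use each original set exactly once. Hence
$$\sigma=\#\{(u_1,\dots,u_k)\in S^k:\ u_1+\dots+u_k=T\}\tag{3}$$
is $k!$ times the original number of solutions. We use this form from now on.

**From a system to one equation.** A *bounded system* is a system of linear equations and inequalities in integer variables, with explicit lower and upper bounds on every variable. Its *size* is the number of variables plus the number of constraints.

**Lemma 10.** From a bounded system of size $s$ one can compute in polynomial time positive integers $a_1,\dots,a_r,t$, with $r=O(s)$, such that the solutions of the system correspond bijectively to the solutions $x\in\mathbb N^r$ of $a\cdot x=t$. A variable with lower bound $0$ is preserved as a coordinate of $x$.

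*Proof.* Shift the lower bounds to $0$ and add slack variables. Compute an upper bound $U\ge1$ for the sum of all variables, and add one more slack variable. The system becomes
$$E_j\cdot x=e_j\quad(0\le j<h),\qquad \textstyle\sum_i x_i=U,\qquad x\in\mathbb N^r.$$
Let $c\ge1$ bound the absolute values of the $e_j$ and of the entries of the $E_j$. Put
$$R=10c(U+1),\qquad a=R^h\mathbf 1+\sum_jR^jE_j,\qquad t=R^hU+\sum_jR^je_j .$$
Every solution of the system satisfies $a\cdot x=t$.

Conversely, $a_i\ge R^h/2$ and $0<t\le R^h(U+1)$. So $a\cdot x=t$ implies $\sum x_i\le2(U+1)$, and hence $|E_j\cdot x-e_j|<R$. Reducing successively modulo $R,R^2,\dots$ recovers all the equations. ∎

### 4.2 A list whose complement has a short definition

Given integers $c_1,\dots,c_N\ge2$, define
$$q_0=0,\qquad q_1=1,\qquad q_{i+1}=c_iq_i-q_{i-1}.$$
This sequence is strictly increasing. Put $Q=q_{N+1}$ and $\mathcal Q=\{q_1,\dots,q_{N+1}\}$.

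**Lemma 11.** One can construct in polynomial time a bounded system of constant size, with a distinguished variable $q\in[1,Q]$, that is solvable exactly when $q\notin\mathcal Q$.

*Proof.* Define $r_{N+1}=0$, $r_N=1$ and $r_{i-1}=c_ir_i-r_{i+1}$. This sequence is strictly decreasing in $i$. The quantity $q_{i+1}r_i-q_ir_{i+1}$ does not depend on $i$. Comparing $i=0$ with $i=N$ shows that it equals $r_0=Q$.

Put $P=r_1$ and $v_i=(q_i,r_i)$. Each pair $v_i,v_{i+1}$ is a basis of the lattice
$$\Gamma=\{(q,r)\in\mathbb Z^2:r\equiv Pq\pmod Q\}.$$
The cones spanned by these pairs cover the nonnegative quadrant. So every point of $\Gamma$ in the quadrant is a nonnegative integer combination of two consecutive $v_i$.

Our system asks for $(q',r'),(q'',r'')\in\Gamma$ with
$$q',q''\ge1,\qquad r',r''\ge0,\qquad q'+q''=q,\qquad r'+r''<Q.$$
Each membership in $\Gamma$ needs one more variable, in the range $[0,P]$.

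Let $v=(q,\,Pq\bmod Q)$, and write it as a combination of consecutive $v_i$. The vector $v_0=(0,Q)$ cannot occur. If $q\notin\mathcal Q$, the coefficients sum to at least $2$, so the system is solvable.

If $q=q_i$, then $v=v_i$, and a solution would express $v_i$ as a sum of two nonzero points of $\Gamma$ in the quadrant. Take the linear form $\ell$ with $\ell(v_{i-1})=\ell(v_i)=1$. Since all $c_j\ge2$, the values $\ell(v_j)$ do not decrease as $j$ moves away from $\{i-1,i\}$. So $\ell\ge1$ on all nonzero points of $\Gamma$ in the quadrant. The sum would then have $\ell\ge2$, a contradiction. ∎

Let $k=2^h$. Call an integer $Z\in[0,Q^k)$ *good* if each of its $k$ base-$Q$ digits $e$ satisfies $e+1\in\mathcal Q$.

**Lemma 12.** In time polynomial in $k$ and the length of $(c_1,\dots,c_N)$, one can construct a bounded system of size $O(\log k)$, with a distinguished variable $Z\in[0,Q^k)$, that is solvable exactly when $Z$ is not good.

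*Proof.* Put $Z_h=Z$. For $j=h,\dots,1$, let $B_j=Q^{2^{j-1}}$ and impose
$$Z_j=B_jX_j+X'_j,\qquad 0\le X_j,X'_j,Z_{j-1}<B_j,\qquad 0\le\epsilon_j\le1,$$
$$|Z_{j-1}-X_j|\le B_j\epsilon_j,\qquad |Z_{j-1}-X'_j|\le B_j(1-\epsilon_j).$$
These constraints say that $Z_{j-1}$ is either the upper or the lower half of the digit string of $Z_j$. So the possible values of $Z_0$ are exactly the digits of $Z$. Add the system of Lemma 11 with $q=Z_0+1$. ∎

### 4.3 Proof of Theorem 4(b)

Take all $c_i=3$, so that $2q_i<q_{i+1}\le3q_i$ for $i\ge1$. Use the system of Lemma 12 with $y=Z$. For fixed $k$, its length $L$ is proportional to $N$, up to constant factors.

Let $\mathcal X$ be the set of the $N^k$ good numbers that do not use the digit $Q-1$. We claim that the midpoint of two distinct members $Z,Z'$ of $\mathcal X$ is never good.

Suppose $Z+Z'=2Z''$ with $Z''$ good. The sum $Z+Z'$ has no carries, and its digits are at most $2q_N-2<Q-2$. If $Z''$ used the digit $Q-1$, then at the lowest such position $2Z''$ would have the digit $Q-2$. So $Z''\in\mathcal X$.

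Each position now gives an equation $q+q'=2q''$ in $\mathcal Q$. Since $q_{i+1}>2q_i$, this forces $q=q'$. Thus $Z=Z'$, which proves the claim.

Now take a piece of rank at most $\rho$ inside the infeasible set. Suppose it contains more than $2^{\rho+1}$ members of $\mathcal X$. Then two of them have lifts $(y,\kappa)$ that agree modulo $2$. By convexity their midpoint belongs to the piece. It is infeasible and lies in $[0,Q^k)$, so it is good, contrary to the claim.

At least $2^{-\rho-1}N^k$ pieces are therefore needed. For large $N$ this is at least $2^{-\rho}L^{k-1}$. The system has $O(\log k)$ variables and inequalities, so we can take $k=2^{\Omega(d)}$. ∎

### 4.4 Theorem 2(a) for Forall-exists and Projection

Start from (3). Subtract $\min S$ from every element and $k\min S$ from $T$. If $T$ becomes negative, the instance is trivial. Otherwise replace each $s$ by $2s+1$ and $T$ by $2T+k$. Now $S=\{s_1,\dots,s_N\}$ consists of odd numbers, with $s_1=1$ and $T\ge k$.

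Let $M$ be the least power of two exceeding both $T$ and $k\max S$. Put $s_{N+1}=1$. Odd numbers are invertible modulo $M$, so we can successively choose $c_i\in[2,M+1]$ such that
$$q_{i+1}=c_iq_i-q_{i-1}\equiv s_{i+1}\pmod M.$$
The residues of $\mathcal Q$ modulo $M$ are then exactly $S$. Also $Q\equiv1\pmod M$, $Q>M$, and $\log Q=O(N\log M)$.

If $Z$ has digits $e_1,\dots,e_k$, then $Z+k\equiv\sum_j(e_j+1)\pmod M$. By the choice of $M$, it follows that $\sigma>0$ exactly when some good $Z$ satisfies $Z\equiv T-k\pmod M$.

Let $Y$ be the number of integers $y\ge0$ with $T-k+My<Q^k$. Add $Z=T-k+My$ and $0\le y<Y$ to the system of Lemma 12. We obtain a bounded system of size $O(\log k)$ such that
$$\sigma=0\iff\text{the system is solvable for every }y\in\{0,\dots,Y-1\}.\tag{4}$$
The right side is an instance of Forall-exists. Equivalently, it says that the projection onto $y$ has exactly $Y$ points. ∎

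## 5. The Frobenius number

We complete the proof of Theorem 2(a). Apply Lemma 10 to the system in (4), with $y$ as the first variable. This gives an equation $\sum_{i\le r}a_ix_i=t$ with $r=O(\log k)$. Every solution has $0\le x_1<Y$, and $\sigma=0$ exactly when all these values of $x_1$ occur.

Put $m=(t+1)Y$ and $D=t+Y$. Define $r+2$ items, each with a value and a cost.

| Item | Value $g_i$ | Cost $\pi_i$ |
|---|---|---|
| $1$ | $a_1+t+1$ | $Da_1$ |
| $2\le i\le r$ | $a_i$ | $Da_i$ |
| $r+1$ | $1$ | $D+1$ |
| $r+2$ | $t+1$ | $1$ |

For $x\in\mathbb N^{r+2}$ write $U=\sum_{i\le r}a_ix_i+x_{r+1}$. Then
$$g\cdot x=U+(t+1)(x_1+x_{r+2}),\qquad \pi\cdot x=DU+x_{r+1}+x_{r+2}.$$

**Claim.** We have $\sigma=0$ if and only if every residue modulo $m$ is the value of a combination of cost at most $Dt$.

Write a residue as $u+(t+1)y$, with $0\le u\le t$ and $0\le y<Y$.

If $u<t$, take $x_{r+1}=u$, $x_{r+2}=y$, and all other coordinates zero. The cost is $Du+u+y\le Dt$.

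If $u=t$, any combination with this residue has $U\equiv t\pmod{t+1}$, so $U\ge t$. Its cost is at most $Dt$ exactly when $U=t$ and $x_{r+1}=x_{r+2}=0$. In that case $(x_1,\dots,x_r)$ solves our equation, and the residue condition says $x_1=y$. This proves the claim.

Now put $R=m(1+Dt\max_i g_i)$, and take the $r+3$ coins
$$m,\qquad C_i=R\pi_i+g_i\quad(1\le i\le r+2).$$
We have $C_i\equiv g_i\pmod m$. In particular $C_{r+1}\equiv1$, so the coins have gcd $1$.

A combination of cost at most $Dt$ uses at most $Dt$ items, so it has $g\cdot x<R$. Hence
$$C\cdot x<R(Dt+1)\iff\pi\cdot x\le Dt .$$

In each residue class modulo $m$, consider the least number of the form $C\cdot x$. The representable numbers in that class are exactly those at least this large. So the largest of these $m$ minima is $F+m$. By the claim,
$$\sigma>0\iff F\ge R(Dt+1)-m .$$
All numbers have polynomial length. This proves Theorem 2(a). ∎

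Kannan [K2] expresses $F$ plus the sum of the coins as the covering radius of a simplex whose dimension is one less than the number of coins. So the same lower bounds hold for covering radii of rational simplices.

## 6. Counting lattice points is hard

### 6.1 A Dedekind–Rademacher sum that stores a set

For integers $P$, $Q\ge1$, $M\ge2$ and $u$, let $A_j(u)$ be the representative of $uQ-(Mj+1)P$ modulo $MQ$ in $\{1,\dots,MQ\}$. Define
$$G(u)=\sum_{j=0}^{Q-1}(Mj+1)A_j(u).$$

**Lemma 13.** Given $M\ge2$ and a nonempty set $S=\{s_1<\dots<s_N\}\subseteq\{0,\dots,M-1\}$, one can compute $P$ and $Q$ in polynomial time such that, for $0\le u<M$,
$$(MQ)^2\,\mathbf 1_S(u)=2G(u)-G(u-1)-G(u+1)+NMQ^2.\tag{5}$$

*Proof.* Put $v_0=(1,0)$, $v_1=(s_1,1)$, and $v_{i+1}=c_iv_i-v_{i-1}$ for $1\le i<2N$, where
$$c_{2j-1}=M,\qquad c_{2j}=M+s_{j+1}-s_j .$$
By induction, $\det(v_i,v_{i+1})=1$ and
$$v_{2j}\equiv(-1)^j(1,0),\qquad v_{2j-1}\equiv(-1)^{j-1}(s_j,1)\pmod M.\tag{6}$$
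The second coordinates increase strictly, because $c_i\ge2$. Define $(P,Q)=v_{2N}$. Then $Q>0$, $M\mid Q$ and $\gcd(P,Q)=1$. Both numbers have $O(N\log M)$ bits.

Write $C(v,v')=\{\alpha v+\beta v':\alpha>0,\ \beta\ge0\}$. The vectors $v_i$ turn counterclockwise within the upper half-plane. So the cones $C(v_i,v_{i+1})$ partition $C(v_0,v_{2N})$.

Fix a linear form $\ell$ that is positive on $v_0$ and $v_{2N}$, and hence on every $v_i$. For an integer $u$, put $z=(u/M,1/M)$. For each of our cones $C=C(v,v')$, let $\tau(C)$ be the constant term at $\varepsilon=0$ of
$$\sum_{x\in C\cap(z+\mathbb Z^2)}e^{-\varepsilon\ell(x)}=\sum_{(\alpha,\beta)}\frac{e^{-\varepsilon\alpha\ell(v)}}{1-e^{-\varepsilon\ell(v)}}\cdot\frac{e^{-\varepsilon\beta\ell(v')}}{1-e^{-\varepsilon\ell(v')}} .$$
The sum on the right runs over $(\alpha,\beta)\in(0,1]\times[0,1)$ with $\alpha v+\beta v'\in z+\mathbb Z^2$.

Let $B_1(x)=x-\frac12$ and $B_2(x)=x^2-x+\frac16$. The expansion
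$$\frac{e^{-\alpha x}}{1-e^{-x}}=\frac1x-B_1(\alpha)+\frac{B_2(\alpha)}2x+O(x^2)$$
gives
$$\tau(C)=\sum_{(\alpha,\beta)}\Big(B_1(\alpha)B_1(\beta)+\frac{\ell(v)}{2\ell(v')}B_2(\alpha)+\frac{\ell(v')}{2\ell(v)}B_2(\beta)\Big).\tag{7}$$
The function $\tau$ is additive over our partition. We evaluate both sides, writing "const" for quantities independent of $u$.

*The large cone.* Its pairs are
$$\alpha=\frac{A_j(u)}{MQ},\qquad\beta=\frac{Mj+1}{MQ}\qquad(0\le j<Q).$$
The numbers $A_j(u)$ are distinct, and all are congruent to $-P$ modulo $M$. So they run over all such numbers in $[1,MQ]$. Thus neither the set of values of $\alpha$ nor the set of values of $\beta$ depends on $u$. By (7),
$$\tau(C(v_0,v_{2N}))=G(u)/(MQ)^2+\text{const}.$$

*The small cones.* Let $\theta_i$ be the fractional part of $\det(v_i,z)$. The cone $C(v_i,v_{i+1})$ has the single pair $(1-\theta_{i+1},\theta_i)$. By (6),
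$$\theta_{2j}=\{(-1)^j/M\},\qquad\theta_{2j-1}=\{\pm(s_j-u)/M\}.$$
In particular, $\theta_i$ does not depend on $u$ when $i$ is even. Sum (7) over the small cones, using $B_1(1-x)=-B_1(x)$, $B_2(1-x)=B_2(x)$ and $v_{i-1}+v_{i+1}=c_iv_i$. The result is
$$\frac12\sum_{i=1}^{2N-1}c_iB_2(\theta_i)-\sum_{i=0}^{2N-1}B_1(\theta_i)B_1(\theta_{i+1})+\text{const}.$$
The second sum vanishes, because $B_1(\theta_{2j-2})+B_1(\theta_{2j})=0$ for every $j$. In the first sum only the odd indices depend on $u$, and for them $c_i=M$.

For $|x|\le1$ we have $B_2(\{x\})=x^2-|x|+\frac16$. Therefore, for $-1\le u\le M$,
$$\frac{G(u)}{(MQ)^2}=\sum_{s\in S}\Big(\frac{(u-s)^2}{2M}-\frac{|u-s|}2\Big)+\text{const}.$$
Taking second differences gives (5). ∎

### 6.2 Proof of Theorem 2(b)

The value $G(u)$ is the number of integer tuples $(j,g,x_1,x_2)$ with
$$0\le j<Q,\qquad1\le x_1\le Mj+1,\qquad1\le x_2\le uQ-(Mj+1)P+MQg\le MQ .$$
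These constraints are linear in $u$ as well. For $|u|\le M$ they imply $|g|\le|P|+2$.

Start from (3) and take $M=2+\max S$. By Lemma 13,
$$(MQ)^{2k}\sigma=\sum_{\substack{0\le u_1,\dots,u_k<M\\u_1+\dots+u_k=T}}\ \prod_{i=1}^k\big(2G(u_i)-G(u_i-1)-G(u_i+1)+NMQ^2\big).$$
Expand the product into $4^k$ terms. After summing over the $u_i$, each term is a known integer times the number of solutions of a bounded system. That system has at most $5k$ variables and $O(k)$ constraints. By Lemma 10, its number of solutions is a denumerant with $O(k)$ variables and polynomial length. ∎

### 6.3 Proof of Corollary 3

Clique is W[1]-hard [DF], and counting cliques is #W[1]-hard [FG]. Parts 1 and 3 follow from Theorem 2 and the reductions in Section 4.1.

For part 2, let the clique size be part of the input. The problem is then NP-hard, and all reductions in Theorem 2(a) take polynomial time. The output contains a number at least $Y\ge Q^{k-1}$, so $L\ge k-1$ and $d=O(\log L)$. On these instances, time $L^{2^{o(d)}}$ is $2^{L^{o(1)}}$. ∎

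## 7. Signed decompositions

### 7.1 Theorem 5(a) and the algorithm for Count

Use the primitive generators of $C$ as coordinates. Then $C$ is the nonnegative orthant. The original lattice becomes a lattice $\Lambda$ of covolume $1/\Delta$, with $\mathbb Z^d\subseteq\Lambda\subseteq\Delta^{-1}\mathbb Z^d$.

Put $R=d(\lceil\log\Delta\rceil+1)$ and $\Sigma=\{t\in\mathbb R_{\ge0}^d:\sum t_i=R\}$. For each integer point $t\in\Sigma$, let $v(t)$ be a shortest nonzero vector of $\Lambda$ in the norm
$$\|x\|_t=\max_i2^{-t_i}|x_i|.$$
Choose its sign so that its first nonzero coordinate is positive. Lenstra's algorithm computes $v(t)$ in time $f(d)L^{O(1)}$. We need two properties.

- By Minkowski's theorem, $\|v(t)\|_t^d\le2^{-R}/\Delta$.
- If $t_i=0$, then $v(t)_i=0$. Indeed, some $t_j$ exceeds $\log\Delta$, so the $j$th unit vector has norm less than $1/\Delta$. Every $x\in\Lambda$ with $x_i\ne0$ has norm at least $1/\Delta$.

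The edgewise subdivision [EG] triangulates $\Sigma$ into $R^{d-1}$ simplices with integer vertices. Two vertices $t,t'$ of one simplex differ by at most $1$ in each coordinate. So $\|v(t')\|_t\le2\|v(t')\|_{t'}$.

For a simplex $\eta$ of the subdivision, let $C_\eta$ be the cone spanned by the vectors $v(t)$ at its vertices. By the first property, their determinant has absolute value at most $d!\,2^d/\Delta$. So $C_\eta$ is either lower-dimensional or has index at most $d!\,2^d$ with respect to $\Lambda$.

Next we show that $[C]$ is a signed sum of the $[C_\eta]$. By our choice of signs, some linear form $h$ is positive on all unit vectors and all $v(t)$. Define two maps from $\Sigma$ to the hyperplane $\{h=1\}$.

- The map $\psi$ is the affine bijection onto $C\cap\{h=1\}$ that respects the coordinate axes.
- The map $\phi$ is affine on each simplex and sends each vertex $t$ to $v(t)/h(v(t))$.

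By the second property, both maps send the facet $t_i=0$ into the hyperplane $x_i=0$. So does the straight-line homotopy between them. They therefore have the same degree over every point with no zero coordinate.

Orient $\{h=1\}$ so that $\psi$ preserves orientation. Computing the two degrees at a generic point gives
$$[C]=\sum_\eta\epsilon_\eta[C_\eta]$$
outside finitely many hyperplanes. Here $\epsilon_\eta\in\{-1,0,1\}$ is the orientation sign of $\phi$ on $\eta$.

Finally, apply Barvinok's decomposition [Ba] to each full-dimensional $C_\eta$. Its index is bounded in terms of $d$, so this produces at most $f(d)$ unimodular cones in time $f(d)L^{O(1)}$. This proves Theorem 5(a).

For Count, insert this decomposition into the dual form of Barvinok's algorithm [BP]. With $A$ and $b$ integral, first replace $b$ by $b+\frac12\mathbf 1$. This keeps the integer points and makes a nonempty polytope full-dimensional.

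The algorithm triangulates the normal cones into at most $m^d$ simplicial cones spanned by rows of $A$. Each has $\log\Delta=O(L)$. It decomposes these cones, passes to polars, applies Brion's theorem, and evaluates the resulting rational function at $(1,\dots,1)$. Apart from the decomposition, these steps take time $f(d)$ times a fixed polynomial in $L^d$ and the number of unimodular cones. The total is $f(d)L^{O(d)}$. ∎

### 7.2 Proof of Theorem 5(b)

We construct a linear functional that has absolute value at most $1$ on unimodular cones and is large on a product of plane cones.

*Plane cones.* Join two rational lines in $\mathbb R^2$ if their primitive generators have determinant $\pm1$. This is the Farey graph. Identify the line through $(a,b)$ with $a/b$, and let $\delta$ be the graph distance from $\infty$.

Let $F_j$ be the Fibonacci numbers, and put $x_j=F_j/F_{j+1}$. The intervals $[x_{2i},x_{2i+1}]$, for $0\le i<N$, are strictly nested and contain $x_{2N}$ in their interiors. The two endpoints of each interval are adjacent. Edges of the Farey graph do not cross, so a path from $\infty$ to $x_{2N}$ visits an endpoint of every interval. Hence $\delta(x_{2N})\ge N$.

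Let $C_N$ be the cone spanned by $(1,0)$ and $(F_{2N},F_{2N+1})$. Its index is $F_{2N+1}\le4^N$.

*A functional for each flag.* Let $\mathcal V=(V_0\subset\dots\subset V_d)$ be a complete rational flag. Choose a positively oriented basis $e_1,\dots,e_d$ with $V_j=\operatorname{span}(e_1,\dots,e_j)$. For a linear combination $g$ of indicators of polyhedral cones in $V_j$, define
$$(\partial_jg)(x)=\lim_{\varepsilon\downarrow0}\big(g(x+\varepsilon e_j)-g(x-\varepsilon e_j)\big)\qquad(x\in V_{j-1}).$$
This map is linear, and it respects equality outside finitely many hyperplanes. It sends a full-dimensional simplicial cone to plus or minus its facet in $V_{j-1}$ if there is one, and to zero otherwise.

Thus $\chi_{\mathcal V}=\partial_1\cdots\partial_d$ is a linear functional with the following values on simplicial cones. If the generators can be ordered as $v_1,\dots,v_d$ with $V_j=\operatorname{span}(v_1,\dots,v_j)$ for all $j$, the value is $\operatorname{sign}\det(v_1,\dots,v_d)$. Otherwise it is zero.

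*Summing over flags.* Let $k=\lfloor d/2\rfloor$, and let $E_j$ be the span of the first $2j$ coordinate vectors. Identify $E_j/E_{j-1}$ with $\mathbb R^2$. Define
$$\Psi(g)=\sum_{\mathcal V:\ V_{2j}=E_j\text{ for all }j\le k}\chi_{\mathcal V}(g)\prod_{j=1}^k\delta(V_{2j-1}/E_{j-1}).$$
For a finite combination of simplicial cones, only finitely many terms are nonzero.

On a simplicial cone, $\Psi$ vanishes unless the generators can be ordered so that $v_1,\dots,v_{2j}$ span $E_j$ for every $j\le k$. In that case the contributing flags come from swaps within the pairs $v_{2j-1},v_{2j}$. So the value is
$$\pm\prod_{j=1}^k\big(\delta(\bar v_{2j-1})-\delta(\bar v_{2j})\big),$$
where the bar denotes the line spanned by the image in $E_j/E_{j-1}$.

If the cone is unimodular, its generator matrix is block triangular with diagonal blocks of determinant $\pm1$. Each pair of lines is then adjacent in the Farey graph, so $|\Psi|\le1$.

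Now take $C=C_N\times\dots\times C_N$ with $k$ factors, multiplied by a ray if $d$ is odd. Then $|\Psi([C])|\ge N^k$, while $\log\Delta\le2kN\le dN$. Every signed decomposition of $C$ therefore has at least $N^k\ge((\log\Delta)/d)^k$ terms. ∎

## 8. What remains open

Theorem 1 concerns the exponent of $L$, and its factor $f(d)$ is very large. We do not know whether the running time can be made $L^{2^{O(d)}}$ with no such factor. The obstacle in our proof is the number of outcomes of the congruence tests. Theorem 5 leaves the exact exponent for signed decompositions between $\lfloor d/2\rfloor$ and $d-1$.
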